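\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\def\bR{{\mathbb R}}
\def\bZ{{\mathbb Z}}
\def\bH{{\mathbb H}}
\def\Mg{{\mathcal M}_g}
\def\Msg{{\mathcal M}_{g,*}}
\def\cC{{\mathcal C}}
\def\cT{{\mathcal T}}
\def\om{{\omega}}
\def\la{{\lambda}}
\def\ga{{\gamma}}

\begin{document}

\title[A Milnor-Wood inequality for surface bundles]
{Measured laminations, Mumford-Morita-Miller classes,
and a Milnor-Wood inequality for surface bundles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An inequality of Milnor-Wood type is proved for every
Mumford-Morita-Miller class $e_k$, even or odd: on the mapping class group of
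a closed surface of genus $g\geq 2$, its Gromov norm is at most
$(21/4)^k(2g-2)$. The {\it linear} dependence on the genus is best possible.
More generally, the norm of a polynomial of degree $r$ in these classes is
shown to have exact order $g^r$, which determines the growth of the norm of
every stable class.

The inequality is satisfied by an {\it explicit cocycle} built from measured
laminations. Its main ingredient is a cancellation, in a singular flat metric,
among the points where the sides of an ideal triangle change the sign of their
slope.

These cocycles are compatible with finite coverings. As a consequence, the
classes $e_k/(2g-2)$ in all genera come from a single bounded class on the
commensurator of a surface group.
\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be a closed oriented surface of genus $g\geq 2$ with fundamental group
$\pi$. Its mapping class groups with and without a base point are related by
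the extension
\begin{equation}
1\longrightarrow\pi\longrightarrow\Msg\longrightarrow\Mg\longrightarrow 1,
\label{eq:birman}
\end{equation}
which models the universal $F$-bundle. All (co)homology will have real
coefficients. If $e\in H^2(\Msg)$ is the Euler class of the tangent bundle
along the fibers and $\int_F$ is integration along the fibers, then
$$
e_k=\int_F e^{k+1}\in H^{2k}(\Mg)\qquad (k\geq 1)
$$
is the {\it $k$-th Mumford-Morita-Miller class}. By the work of Miller
\cite{Miller}, Morita \cite{Morita87} and Madsen and Weiss \cite{MW}, the
stable cohomology of $\Mg$ is the polynomial algebra on these classes.

The {\it Gromov norm} $\|\alpha\|_\infty\in[0,\infty]$ of a cohomology class is
the infimum of the supremum norms of the cocycles representing it, and $\alpha$
is {\it bounded} if this is finite \cite{Gromov}. The norm controls the value of
$\alpha$ on a closed oriented manifold $B$ in terms of the simplicial volume
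$\|B\|$. For example, the inequality of Milnor \cite{Milnor} and Wood
\cite{Wood} expresses the fact that the Euler class of flat circle bundles has
norm at most $1/2$.

The study of surface bundles from this point of view goes back to Morita
\cite{Morita88}. He showed that $e$ is the Euler class of a flat circle bundle,
that the odd classes are bounded because they come from
$\mathrm{Sp}(2g,\bZ)$, and that all $e_k$ vanish on amenable subgroups. He
conjectured that the even classes are bounded as well and asked for explicit
bounded cocycles \cite[\S6.7]{Morita99}. Bowden \cite{Bowden} proved the weaker
property of hyperbolicity. The boundedness of all $e_k$ is the subject of a
preprint of Hamenst\"adt \cite{Hamenstadt}, which works with the zeros of
families of abelian differentials. Theorem~2 of that preprint is a qualitative
statement, and our arguments are independent of it.

For an inequality valid for all surface bundles, one needs to know how the
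norms depend on the genus. For $e_1$, a bound linear in $g$ comes from Meyer's
signature cocycle \cite{Meyer}, and better constants are given by the signature
inequalities of Kotschick \cite{Kotschick} and of \cite{Hamenstadt}. In the
other direction, Kastenholz \cite{Kastenholz} has shown that the norms of
polynomials in the $e_k$ tend to infinity with $g$. To our knowledge, the rate
of growth has not been determined for any even class.

In this paper, we determine it for all classes. We prove in \S4 that
\begin{equation}
\|e_k\|_\infty\leq \Bigl(\frac{21}{4}\Bigr)^k(2g-2)
\qquad (k\geq 1,\ g\geq 2),
\label{eq:main}
\end{equation}
so every oriented $F$-bundle over a closed oriented $2k$-manifold $B$ satisfies
$$
|\langle e_k,[B]\rangle|\leq \Bigl(\frac{21}{4}\Bigr)^k\,|\chi(F)|\,\|B\|.
$$
We deduce in \S5 that a stable class which is a polynomial of degree $r$ in the
$e_k$ has norm of exact order $g^r$. In particular, \eqref{eq:main} has the
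correct order in $g$. We make no claim that its constant is optimal.

The difficulty is that integration along the fibers does not preserve
boundedness. If $M$ is a hyperbolic mapping torus and $N$ is a closed hyperbolic
manifold, then $M\times N\to S^1\times N$ is a surface bundle whose total space
has positive simplicial volume while its base does not. However, a cocycle which
has degree exactly two in the fiber direction can be integrated at the cost of a
factor $\|F\|=4g-4$. We shall show that multiplication by $e$ preserves cocycles
of this kind and increases their norms by a factor which is independent of the
genus.

Our tool is a lift of the orientation cocycle of the circle at infinity. A
maximal geodesic lamination $\la$ assigns to three generic points of the circle
the complementary triangle which separates them, and this lifts the orientation
cocycle to a cocycle with values in $0$-chains. It is known that such a lift,
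combined with a cone construction, makes cup products vanish in the bounded
cohomology of the {\it fiber}. This is the argument of Bucher and Frigerio
\cite{BF}, who use the area form; see also the earlier vanishing theorems in
\cite{Morita88}\cite{BM}\cite{Heuer}\cite{Marasco}. The lift is not invariant
under the mapping class group. The new point is that the lifts given by any two
laminations, however complicated their intersection, differ by the boundary of a
cocycle with values in $1$-chains of norm at most $7/2$. Three laminations then
determine a bounded operator on $2$-cocycles, and $e_k$ is obtained from a
product of $k$ such operators.

The sections are arranged as follows. In \S2, we introduce marked laminations
and the corresponding lifts of the orientation cocycle. Two such lifts are
compared in \S3 by means of flat geometry. The cocycles for the $e_k$ are
constructed in \S4, where we prove \eqref{eq:main} together with a more general
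inequality for $\int_F e^k\beta$, with $\beta$ any bounded class of degree two.
In \S5, we treat the growth of the norms of stable classes and extend our
cocycles to the commensurator of $\pi$. Some open questions are collected in
\S6.

\section{Marked laminations and the orientation cocycle}

We use the following standard facts \cite{Gromov}\cite{Frigerio}. The norm
$\|\cdot\|_\infty$ is submultiplicative under cup products and does not increase
under pull back. The $\ell^1$-seminorm on homology satisfies
$$
\|z\|_1=\sup\{\langle\alpha,z\rangle:\|\alpha\|_\infty\leq 1\}.
$$
The classifying map of a connected CW complex induces an isometric isomorphism
from the bounded cohomology of its fundamental group to its own. Finally,
$\|F\|=4g-4$.

Realize $\pi$ as a Fuchsian group acting on the hyperbolic plane $\bH$, with
origin $0$ and oriented circle at infinity $S$. The letter $\pi'$ will always
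denote a subgroup of finite index in $\pi$, and $F'=\bH/\pi'$ the corresponding
surface, of genus $g'$. An isomorphism between two such subgroups is a
quasi-isometry and is induced by conjugation by its boundary map, which is a
homeomorphism of $S$. The orientation-preserving homeomorphisms arising in this
way form a group $\cC$, the (oriented) {\it commensurator} of $\pi$. By the
Dehn-Nielsen theorem \cite{FM}, the normalizer of $\pi'$ in $\cC$ is the mapping
class group ${\mathcal M}_{g',*}$ of $F'$.

The {\it orientation cocycle} $\om(x,y,z)$ on $S$ is $1$ or $-1$ according to
the cyclic order of three distinct points, and is $0$ if two of them coincide.
Its restriction to any orbit defines a class $[\om]\in H^2(\Msg)$, and Morita's
theorem \cite{Morita88} mentioned above says that
\begin{equation}
e=-\tfrac12[\om]\in H^2(\Msg).
\label{eq:euler}
\end{equation}
The sign reflects the values $2-2g$ and $4g-4$ of $e$ and $[\om]$ on $[F]$.

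It is convenient to discard the special points of $S$.

\begin{definition}
A point $x\in S$ is {\it transitive} if, for every $\pi'$, every $y\neq x$ and
all nonempty open sets $U,V\subset S$, there is a sequence $\ga_n\in\pi'$ with
$$
x\in\ga_nU,\qquad y\in\ga_nV,\qquad \ga_n(0)\to x.
$$
The set of transitive points is denoted by $\Omega$.
\end{definition}

\begin{lemma}
The set $\Omega$ is nonempty and $\cC$-invariant, and $\pi$ acts freely on it.
No point of $\Omega$ is an endpoint of a leaf of a $\pi'$-invariant geodesic
lamination of $\bH$.
\label{lem:omega}
\end{lemma}

\begin{proof}
The geodesic flow of each of the countably many surfaces $F'$ is ergodic. Hence
for almost every $x$, every geodesic ending at $x$ has the whole unit tangent
bundle of each $F'$ as its forward limit set. Apply this to the geodesic from
$y$ to $x$ and to a vector tangent to a geodesic from $V$ to $U$. It follows
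that $x$ is transitive.

Given $\varphi\in\cC$ and $\pi'$, choose $\pi''$ of finite index in $\pi$ with
$\varphi\pi''\varphi^{-1}\subset\pi'$. If $\ga_n\in\pi''$ and $\ga_n(0)\to x$,
then $(\varphi\ga_n\varphi^{-1})(0)\to\varphi(x)$. This proves invariance.

If $x$ is transitive, then any geodesic ending at $x$ has dense $\pi'$-orbit in
the space of geodesics of $\bH$. It is therefore not an axis of an element of
$\pi$, whose orbit is locally finite. Nor is it a leaf of an invariant
lamination, since it crosses some of its translates.
\end{proof}

A measured geodesic lamination $\la$ of $\bH$, invariant under some $\pi'$, is
{\it maximal} if all complementary regions of its support are ideal triangles.
Almost every measured lamination of $F$ is maximal, and a maximal one is minimal
on $F'$, that is, every leaf is dense in its support; see \cite{CB}\cite{PH} for
the general theory. Let $\cT(\la)$ be the set of complementary triangles in
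$\bH$. The group $\pi'$ acts freely on $\cT(\la)$ because it is torsion free.
Regarding laminations as measures on pairs of points of $S$, we see that $\cC$
permutes the maximal laminations. The vertices of a triangle $T\in\cT(\la)$ cut
$S$ into three open arcs, the {\it arcs of $T$}, and these cover $\Omega$.

\begin{lemma}
If $\la$ is maximal and $x,y,z\in\Omega$ are distinct, then there is exactly one
triangle $m_\la(x,y,z)\in\cT(\la)$ having one of these points in each of its
arcs.
\label{lem:median}
\end{lemma}

\begin{proof}
If $T\neq T'$, then some arc of $T$ contains two arcs of $T'$. This gives
uniqueness.

By transitivity, some leaf separates $x$ from $y$. After renaming the points,
we may assume that some leaf separates $x$ from $\{y,z\}$. The open arcs around
$x$ cut off by such leaves are nested, and their union is an arc which contains
neither $y$ nor $z$. Its endpoints are distinct and span a leaf $L$, because the
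lamination is closed. They differ from $y$ and $z$ by Lemma~\ref{lem:omega}, so
$L$ is the last leaf separating $x$ from $\{y,z\}$. In particular, $L$ is not a
limit of leaves from the side away from $x$, and so it bounds a triangle $T$ on
that side. If $y$ and $z$ were in the same arc of $T$, then another side of $T$
would be a later separating leaf. Thus $T$ is as required.
\end{proof}

For $T\in\cT(\la)$ and distinct $x,y\in\Omega$, put $r_T(x,y)=1/2$ if the
positively oriented arc from $x$ to $y$ contains at least two vertices of $T$,
and $r_T(x,y)=-1/2$ otherwise. With $r_T(x,x)=0$, this function is
antisymmetric. On a positively oriented triple $s=(x,y,z)$, its coboundary
$$
\delta r_T(s)=r_T(x,y)+r_T(y,z)+r_T(z,x)
$$
is $-3/2$ if $T=m_\la(s)$ and $-1/2$ otherwise. Define $\om_T(s)$ to be $\om(s)$
if $s$ consists of distinct points and $T=m_\la(s)$, and to be $0$ otherwise.
Then
\begin{equation}
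\om_T=-\tfrac12\om-\delta r_T,\qquad \om=\sum_{T\in\cT(\la)}\om_T .
\label{eq:omT}
\end{equation}
In particular, each $\om_T$ is an alternating cocycle on $\Omega$.

From now on, $G$ is a group which contains and commensurates $\pi$, and whose
conjugation action preserves orientation, so that it induces a homomorphism
$G\to\cC$. We also fix a nonempty $G$-set $X$ with an equivariant map
$X\to\Omega$, through which functions on powers of $\Omega$ become functions on
powers of $X$. The cases needed are $G=\Msg$ or $\cC$ with $X=\Omega$, and the
fundamental group $G$ of the total space of an $F$-bundle with $X=G$ mapped onto
an orbit in $\Omega$.

Let $C_n=\Lambda^{n+1}\bR[X]$ be the space of oriented $n$-chains on $X$. We
write $[x_0,\dots,x_n]$ for $x_0\wedge\dots\wedge x_n$ and use the $\ell^1$-norm
with respect to these simplices. The boundary operator is the antiderivation
with $\partial[x]=1$, and $C_*$ is a resolution of $\bR$. It is free over
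$\bR[\pi]$ because $\pi$ is torsion free and acts freely on $X$. For a vector
space $V$, let $Z(V)$ denote the space of alternating $2$-cocycles $X^3\to V$,
or equivalently of linear maps $C_2\to V$ which vanish on $\partial C_3$.

\begin{definition}
A {\it marked lamination} is a pair $\mu=(\la,\xi)$, where, for some $\pi'$,
$\la$ is a $\pi'$-invariant maximal measured lamination and $\xi:\cT(\la)\to X$
is a $\pi'$-equivariant map. We associate to it the cocycle
$$
a_\mu=\sum_{T\in\cT(\la)}\om_T\cdot[\xi(T)]\ \in\ Z(C_0).
$$
\end{definition}

At most one term of this sum is nonzero on any triple, and
$\partial a_\mu=\om$ by \eqref{eq:omT}. The group $G$ acts on marked laminations
by $\varphi\mu=(\varphi\la,\varphi\xi\varphi^{-1})$, and
$a_{\varphi\mu}(\varphi s)=\varphi\, a_\mu(s)$. There are marked laminations
fixed by all of $\pi$: take a maximal lamination of $F$ and choose $\xi$ freely
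on one triangle from each $\pi$-orbit.

\section{Comparison of two marked laminations}

The following result is the geometric content of the paper.

\begin{theorem}
To every ordered pair $\mu,\mu'$ of marked laminations one can associate a
cocycle $b_{\mu\mu'}\in Z(C_1)$ so that, for all $s\in X^3$ and $\varphi\in G$:
\begin{enumerate}
\item $\partial b_{\mu\mu'}(s)=a_{\mu'}(s)-a_\mu(s)$;
\item $b_{\mu\mu'}(s)$ has coefficients in $\frac12\bZ$ and
$\|b_{\mu\mu'}(s)\|_1\leq 7/2$;
\item $b_{\varphi\mu,\varphi\mu'}(\varphi s)=\varphi\, b_{\mu\mu'}(s)$.
\end{enumerate}
\label{th:b}
\end{theorem}

The proof needs some preparation in flat geometry. Let $\la,\la'$ be maximal
laminations with different supports, and choose $\pi'$ preserving both. A
nonzero measured lamination of $F'$ having zero intersection number with $\la$
is supported in $\la$ by maximality, so has the same support by minimality. It
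therefore has positive intersection number with $\la'$. Two measured laminations
with this filling property are the vertical and horizontal laminations of a
holomorphic quadratic differential on $F'$, which is unique up to isotopy
\cite{GM}. We take $\la$ to be vertical and $\la'$ horizontal, and denote by $P$
the universal cover of $F'$ with the resulting singular flat metric.

The plane $P$ is a complete $\mathrm{CAT}(0)$ space, equivariantly
quasi-isometric to $\bH$, and $P\cup S$ is a closed disk. Thus any point of $P$
is joined to any point of $P\cup S$ by a unique geodesic. A piecewise straight
path turning only at zeros of the differential is a geodesic if and only if it
makes an angle of at least $\pi$ on both sides at each of them. (For these facts
see \cite{BH}. In statements about angles, $\pi$ has its usual meaning.)

In the correspondence between foliations and laminations \cite{Levitt}, the
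complementary regions of $\la$ correspond to the connected components of the
union of the singular vertical leaves of $P$, and their ideal vertices to the
ends of these components. Since the regions are triangles, all zeros are simple
and there is no vertical saddle connection, and likewise no horizontal one.
From each zero $p\in P$ there therefore issue six geodesic rays, its
{\it prongs}, alternately vertical and horizontal, which meet no other zero. The
vertical prongs end at the vertices of a triangle $T_p\in\cT(\la)$ and the
horizontal ones at the vertices of a triangle $T'_p\in\cT(\la')$. Both
$p\mapsto T_p$ and $p\mapsto T'_p$ are bijections.

The six prongs have distinct endpoints by uniqueness of geodesics. They cut $P$
into six open {\it sectors} of angle $\pi/2$, and $S$ into six corresponding
open arcs. A geodesic ray from $p$ to a point $x\in\Omega$ is not a prong, so it
starts into an open sector. It cannot meet a prong later, again by uniqueness of
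geodesics. Hence it stays in that sector, and $x$ lies in the corresponding arc.

\begin{definition}
For distinct $x,y\in\Omega$, let $O(x,y)$ be the set of zeros $p$ for which $x$
and $y$ lie in {\it opposite} arcs among the six arcs of $p$. For any zero $p$,
set
$$
\rho_p(x,y)=r_{T_p}(x,y)-r_{T'_p}(x,y).
$$
\end{definition}

If the positive arc from $x$ to $y$ contains at most two of the six endpoints,
then both terms in $\rho_p$ are $-1/2$. If it contains at least four, then both
are $1/2$. If it contains exactly three, then they differ. Thus
$\rho_p(x,y)=\pm1$ for $p\in O(x,y)$, and $\rho_p(x,y)=0$ for all other zeros.

\begin{lemma}
Let $x,y\in\Omega$ be distinct. There is a unique geodesic line $\ell(x,y)$ in
$P$ from $x$ to $y$. It contains $O(x,y)$, and the points of $O(x,y)$ form a
bi-infinite sequence $(p_i)_{i\in\bZ}$ along it, tending to $x$ and $y$ at its
two ends. Furthermore,
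$$
\rho_{p_{i+1}}(x,y)=-\rho_{p_i}(x,y)\qquad (i\in\bZ).
$$
\label{lem:alternate}
\end{lemma}

\begin{proof}
Take for $U,V$ two opposite arcs of some zero $p$. The transitivity of $x$ gives
zeros $\ga_np\in O(x,y)$ tending to $x$. In the same way, $O(x,y)$ accumulates
at $y$.

If $p\in O(x,y)$, then the rays from $p$ to $x$ and $y$ start into opposite open
sectors. They make an angle strictly greater than $\pi$ on both sides, so their
union is a geodesic line. Another line with the same endpoints would bound a
flat strip with this one \cite[II.2.13]{BH}, forcing the angle on one side at
$p$ to equal $\pi$. Hence the line is unique and contains all of $O(x,y)$. Since
the zeros are discrete, $O(x,y)$ is a sequence as asserted.

The line is thus a bi-infinite concatenation of saddle connections. None of them
is vertical or horizontal, so each has positive or negative slope. The six
sectors at a zero consist alternately of directions of positive and of negative
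slope. At a zero on the line, the two directions of the line cannot be in equal
or adjacent sectors, for the angle between them would be less than $\pi$. Either
their sectors are two apart, and the sign of the slope is unchanged, or they are
opposite, and the sign changes. In other words, {\it $O(x,y)$ is the set of
points where the slope of $\ell(x,y)$ changes sign}.

Suppose that the line arrives at $p\in O(x,y)$ with positive slope. The sector
containing $x$ then runs counter-clockwise from a horizontal prong to a vertical
one. The three endpoints in the positive arc from $x$ to $y$ are therefore
vertical, horizontal and vertical, and $\rho_p(x,y)=1$. If the line arrives with
negative slope, then $\rho_p(x,y)=-1$ in the same way. The last assertion
follows.
\end{proof}

With $(p_i)$ ordered from $x$ to $y$, define a locally finite oriented $1$-chain
on the set of zeros by
$$
W(x,y)=\frac12\sum_{i\in\bZ}\rho_{p_{i+1}}(x,y)\,[p_i,p_{i+1}],
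$$
and put $W(x,x)=0$. By Lemma~\ref{lem:alternate} and the antisymmetry of
$\rho_p$,
\begin{equation}
W(y,x)=-W(x,y),\qquad \partial W(x,y)=\sum_p\rho_p(x,y)\,[p].
\label{eq:W}
\end{equation}
Its coboundary
$$
w(x,y,z)=W(x,y)+W(y,z)+W(z,x)
$$
is an alternating cocycle on $\Omega$. From \eqref{eq:omT} and \eqref{eq:W}, we
obtain
\begin{equation}
\delta\rho_p=\om_{T'_p}-\om_{T_p},\qquad
\partial w=\sum_p(\om_{T'_p}-\om_{T_p})\,[p].
\label{eq:dw}
\end{equation}

\begin{lemma}
For all $x,y,z\in\Omega$, the chain $w(x,y,z)$ is a sum of at most five edges
with coefficients $\pm1/2$.
\label{lem:five}
\end{lemma}

\begin{proof}
We may assume that $x,y,z$ are distinct. Let $L_x=O(x,y)\cap O(x,z)$, and define
$L_y$ and $L_z$ similarly. At a zero in $L_x$, the points $y$ and $z$ lie in the
same arc. Hence no zero belongs to all three of $O(x,y),O(y,z),O(z,x)$, and the
sets $L_x,L_y,L_z$ are disjoint.

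Call a zero $p$ {\it exceptional} if it belongs to exactly one of
$O(x,y)$, $O(y,z)$, $O(z,x)$. In this case $\delta\rho_p(x,y,z)=\pm1$, so by
\eqref{eq:dw} either $T_p=m_\la(x,y,z)$ or $T'_p=m_{\la'}(x,y,z)$. There are
therefore at most two exceptional zeros. The sequence $O(x,y)$ is the disjoint
union of $L_x$, $L_y$ and the exceptional zeros which it contains.

If $p\in L_x$, then $\ell(x,y)$ and $\ell(x,z)$ both contain the ray from $p$ to
$x$, and they change the sign of their slope at the same points of this ray.
Thus $L_x$ is a common initial segment of the sequences $O(x,y)$ and $O(x,z)$.
It is a proper segment, since otherwise the two lines would coincide. Likewise,
$L_y$ is a proper final segment of $O(x,y)$. As $L_x\cup L_y$ has finite
complement in this bi-infinite sequence, both segments are nonempty, and $L_x$
has a last element $p_x$. Define $p_y$ and $p_z$ in the same way.

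For $p\in L_x$ we have $\rho_p(x,y)=\rho_p(x,z)$. Hence the edges between
consecutive points of $L_x$ cancel in $W(x,y)+W(z,x)=W(x,y)-W(x,z)$, and
similarly at $y$ and $z$. The remaining edges form a closed polygon whose
vertices are $p_x,p_y,p_z$ and the exceptional zeros. It has at most five sides.
\end{proof}

\begin{example}
The chain $w(s)$ can be read off from this proof. Let $p$ and $p'$ be the zeros
with $T_p=m_\la(s)$ and $T'_{p'}=m_{\la'}(s)$. If $p=p'$, then there is no
exceptional zero and $w(s)$ is a cycle, so
$$
w(s)=\pm\tfrac12\,\partial[p_x,p_y,p_z].
$$
If $p\neq p'$, then both are exceptional and the polygon is a pentagon. In this
case, $w(s)$ is $\om(s)$ times the average of the two paths from $p$ to $p'$
around the pentagon.
\end{example}

\begin{proof}[Proof of Theorem \ref{th:b}]
Write $\mu=(\la,\xi)$ and $\mu'=(\la',\xi')$. If $\la$ and $\la'$ have the same
support, then
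$$
b_{\mu\mu'}=\sum_{T\in\cT(\la)}\om_T\cdot[\xi(T),\xi'(T)]
$$
has all the required properties. Otherwise, let $\xi_*$ be the map on chains
induced by $p\mapsto\xi(T_p)$, and set
$$
b_{\mu\mu'}=\xi_*w+\sum_p\om_{T'_p}\cdot[\xi(T_p),\xi'(T'_p)].
$$
Both summands are cocycles. On any triple, the first has norm at most $5/2$ by
Lemma~\ref{lem:five}, and the second consists of at most one edge. This proves
(2). By \eqref{eq:dw},
\begin{align*}
\partial b_{\mu\mu'}
&=\sum_p(\om_{T'_p}-\om_{T_p})[\xi(T_p)]
+\sum_p\om_{T'_p}\bigl([\xi'(T'_p)]-[\xi(T_p)]\bigr)\\
&=a_{\mu'}-a_\mu,
\end{align*}
which is (1).

By the uniqueness of the quadratic differential, the plane $P$ with its two
foliations and its identification $\partial P=S$ depends only on $(\la,\la')$.
In particular, it does not change when $\pi'$ is replaced by a smaller subgroup.
The plane of $(\varphi\la,\varphi\la')$ is the same oriented plane with the
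identification of its boundary composed with $\varphi$. Every step of the
construction therefore commutes with $\varphi$, and (3) follows.
\end{proof}

\section{Bounded cocycles for the Mumford-Morita-Miller classes}

For three marked laminations $\mu_0,\mu_1,\mu_2$, the cocycle
$$
c_{\mu_0\mu_1\mu_2}=b_{\mu_0\mu_1}+b_{\mu_1\mu_2}-b_{\mu_0\mu_2}\in Z(C_1)
$$
takes its values in $1$-cycles of norm at most $21/2$, by Theorem~\ref{th:b}. We
may evaluate a real cocycle on the cones over these cycles.

\begin{definition}
The operator $K_{\mu_0\mu_1\mu_2}:Z(\bR)\to Z(\bR)$ is given by
$$
(K_{\mu_0\mu_1\mu_2}f)(s)=f\bigl(c_{\mu_0\mu_1\mu_2}(s)\wedge[x]\bigr)
\qquad (s\in X^3),
$$
where $x$ is any point of $X$.
\end{definition}

The choice of $x$ is immaterial, because
$c\wedge[x']-c\wedge[x]=\partial(c\wedge[x,x'])$ for a $1$-cycle $c$. Using the
same $x$ for all $s$, we see that the result is indeed a cocycle. The operators
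are $G$-equivariant, and they satisfy
\begin{gather}
\|K_{\mu_0\mu_1\mu_2}f\|_\infty\leq\tfrac{21}{2}\|f\|_\infty,
\label{eq:Knorm}\\
K_{\mu_1\mu_2\mu_3}-K_{\mu_0\mu_2\mu_3}+K_{\mu_0\mu_1\mu_3}
-K_{\mu_0\mu_1\mu_2}=0.
\label{eq:Kcocycle}
\end{gather}
A $\pi'$-invariant element $f\in Z(\bR)$ determines a class in
$H^2(\pi')=H^2(F')$, represented by its pull back under an orbit map
$\pi'\to X$. Hence
\begin{equation}
|\langle f,[F']\rangle|\leq(4g'-4)\|f\|_\infty .
\label{eq:pair}
\end{equation}

For the rest of this section, assume that $\pi$ is normal in $G$, and put
$Q=G/\pi$. The class $e\in H^2(G)$ is pulled back from $\Msg$. Choose a marked
lamination $\mu$ fixed by $\pi$, so that $q\mu$ is defined for $q\in Q$. We
write $a_q$, $b_{q_0q_1}$ and $K_{q_0q_1q_2}$ for the objects attached to these
translates of $\mu$.

\begin{theorem}
Let $\beta\in H^2(G)$ be the class of a $G$-invariant cocycle $f\in Z(\bR)$.
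For every $k\geq 1$, the class $\int_Fe^k\beta\in H^{2k}(Q)$ is represented by
the homogeneous cocycle
$$
(q_0,\dots,q_{2k})\longmapsto\Bigl(-\frac12\Bigr)^k
\bigl\langle K_{q_0q_1q_2}K_{q_2q_3q_4}\cdots
K_{q_{2k-2}q_{2k-1}q_{2k}}f,\ [F]\bigr\rangle .
$$
Its supremum norm is at most $(21/4)^k(4g-4)\|f\|_\infty$.
\label{th:cocycle}
\end{theorem}

Before giving the proof, we describe integration along the fibers and
multiplication by $e$ on the level of cochains. Let $A^{n,m}$ be the space of
$G$-invariant functions on $Q^{n+1}\times X^{m+1}$ which are alternating in the
variables from $X$. The complex $\bR[Q^{*+1}]\otimes C_*$ is a free resolution
of $\bR$ over $\bR[G]$, since $C_*$ is free over $\bR[\pi]$. The total complex
of $A^{*,*}$ therefore computes $H^*(G)$, and its filtration by $n$ gives the
Hochschild-Serre spectral sequence $E_2^{n,m}=H^n(Q;H^m(\pi))$; see
\cite{Brown}.

An element of the single summand $A^{n,2}$ is a cocycle of the total complex
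precisely when it is a $G$-equivariant map $h:Q^{n+1}\to Z(\bR)$ with
$\delta_Qh=0$, where $\delta_Q$ is the homogeneous coboundary in the variables
from $Q$. We say that such an $h$ is a {\it cocycle of type $(n,2)$}. Its values
are $\pi$-invariant. Integration along the fibers is the edge homomorphism
$$
H^{n+2}(G)\longrightarrow E_\infty^{n,2}\subset E_2^{n,2}
=H^n(Q;H^2(\pi))=H^n(Q),
$$
so for a cocycle of type $(n,2)$ with $n$ even,
\begin{equation}
\int_F[h]=\bigl[(q_0,\dots,q_n)\mapsto
\langle h(q_0,\dots,q_n),[F]\rangle\bigr].
\label{eq:integrate}
\end{equation}

\begin{proposition}
If $h$ is a cocycle of type $(n,2)$ with $n$ even, then
$$
(Kh)(q_0,\dots,q_{n+2})=K_{q_0q_1q_2}\bigl(h(q_2,\dots,q_{n+2})\bigr)
$$
is a cocycle of type $(n+2,2)$, and $[Kh]=[\om]\cup[h]$ in $H^{n+4}(G)$.
\label{prop:K}
\end{proposition}

\begin{proof}
The first assertion follows from equivariance, \eqref{eq:Kcocycle} and the
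Leibniz rule.

For the second, we use the free resolution
$\bR[Q^{*+1}]\otimes C_*\otimes C_*$. A cochain of degree $(i,j,l)$ is a
$G$-invariant function of $(q_0,\dots,q_i;s;t)$ which is linear in $s\in C_j$
and in $t\in C_l$. The total differential is
$$
D=\delta_Q+(-1)^i\delta_s+(-1)^{i+j}\delta_t .
$$
The product $[\om]\cup[h]$ is represented in degree $(n,2,2)$ by
$$
\Phi(q_0,\dots,q_n;s;t)=\om(s)\,h(q_0,\dots,q_n)(t).
$$
Applying the augmentation to the last factor of the resolution, we see that
$[Kh]$ is represented in degree $(n+2,2,0)$ by
$$
\Psi(q_0,\dots,q_{n+2};s;[x])=(Kh)(q_0,\dots,q_{n+2})(s).
$$
Define cochains $u$ and $v$, of degrees $(n,2,1)$ and $(n+1,2,0)$, by
\begin{align*}
u(q_0,\dots,q_n;s;t)&=h(q_0,\dots,q_n)\bigl(a_{q_0}(s)\wedge t\bigr),\\
v(q_0,\dots,q_{n+1};s;t)&=h(q_1,\dots,q_{n+1})\bigl(b_{q_0q_1}(s)\wedge t\bigr).
\end{align*}
(For fixed $q_i$, the cochain $u$ is the cone construction of \cite{BF}.) Both
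are $G$-invariant, and $\delta_su=\delta_sv=0$ because $a_q$ and $b_{q_0q_1}$
are cocycles.

The values of $h$ vanish on boundaries, and
\begin{align*}
\partial(a_{q_0}(s)\wedge t)&=\om(s)\,t-a_{q_0}(s)\wedge\partial t,\\
\partial(b_{q_0q_1}(s)\wedge t)&=(a_{q_1}(s)-a_{q_0}(s))\wedge t
+b_{q_0q_1}(s)\wedge\partial t .
\end{align*}
It follows that $\delta_tu=\Phi$ and $\delta_tv=-\Theta$, where
$$
\Theta(q_0,\dots,q_{n+1};s;t)=
h(q_1,\dots,q_{n+1})\bigl((a_{q_1}(s)-a_{q_0}(s))\wedge t\bigr).
$$

In $\delta_Qu$, the term omitting $q_0$ is
$h(q_1,\dots,q_{n+1})(a_{q_1}(s)\wedge t)$. All other terms involve $a_{q_0}$,
and since $\delta_Qh=0$ they add up to
$-h(q_1,\dots,q_{n+1})(a_{q_0}(s)\wedge t)$. Thus $\delta_Qu=\Theta$.

In $\delta_Qv$, the terms omitting $q_0$ and $q_1$ involve $b_{q_1q_2}$ and
$-b_{q_0q_2}$. All other terms involve $b_{q_0q_1}$, and
$$
\sum_{i=2}^{n+2}(-1)^ih(q_1,\dots,\widehat{q_i},\dots,q_{n+2})
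=h(q_2,\dots,q_{n+2}).
$$
Hence
$$
\delta_Qv=h(q_2,\dots,q_{n+2})
\bigl((b_{q_1q_2}-b_{q_0q_2}+b_{q_0q_1})(s)\wedge t\bigr)=\Psi .
$$
As $n$ is even, we find $Du=\Theta+\Phi$ and $Dv=\Psi+\Theta$. Therefore
$D(u-v)=\Phi-\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:cocycle}]
The constant function on $Q$ with value $f$ is a cocycle of type $(0,2)$
representing $\beta$. By \eqref{eq:euler} and $k$ applications of
Proposition~\ref{prop:K}, the class $e^k\beta$ is represented by the cocycle
$(-1/2)^kK^kf$ of type $(2k,2)$. The formula now follows from
\eqref{eq:integrate}, and the estimate from \eqref{eq:Knorm} and
\eqref{eq:pair}.
\end{proof}

Take the extension \eqref{eq:birman}, with $X=\Omega$ and $f=-\om/2$. Since
$2K_{q_0q_1q_2}$ preserves integer-valued cocycles, we arrive at the main result.

\begin{theorem}
For all $g\geq 2$ and $k\geq 1$, the class $e_k\in H^{2k}(\Mg)$ is represented
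by the cocycle
$$
(q_0,\dots,q_{2k})\longmapsto\Bigl(-\frac12\Bigr)^{k+1}
\bigl\langle K_{q_0q_1q_2}\cdots K_{q_{2k-2}q_{2k-1}q_{2k}}\om,\ [F]\bigr\rangle,
$$
whose values lie in $2^{-2k-1}\bZ$ and have absolute value at most
$(21/4)^k(2g-2)$. In particular,
$$
\|e_k\|_\infty\leq\Bigl(\frac{21}{4}\Bigr)^k(2g-2).
$$
\label{th:main}
\end{theorem}

For surface bundles, Theorem~\ref{th:cocycle} takes the following form.

\begin{corollary}
Let $E\to B$ be an oriented $F$-bundle over a connected CW complex, and let
$k\geq1$. Every bounded class $\beta\in H^2(E)$ satisfies
$$
\Bigl\|\int_Fe^k\beta\Bigr\|_\infty\leq
\Bigl(\frac{21}{4}\Bigr)^k\|F\|\,\|\beta\|_\infty .
$$
If $B$ is a closed oriented manifold of dimension $2k$, then
$$
\|e^k\cap[E]\|_1\leq\Bigl(\frac{21}{4}\Bigr)^k\|F\|\,\|B\|,\qquad
|\langle e_k,[B]\rangle|\leq\Bigl(\frac{21}{4}\Bigr)^k|\chi(F)|\,\|B\|.
$$
If moreover $B$ is hyperbolic, then
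$|\langle e_k,[B]\rangle|\leq A_k|\chi(E)|$, where $A_k$ depends only on $k$.
\label{cor:bundles}
\end{corollary}

\begin{proof}
Since $\pi$ has trivial center, $G=\pi_1E$ is an extension of $Q=\pi_1B$ by
$\pi$. The bundle is determined by its monodromy \cite{EE}, so it is pulled back
from the $F$-bundle $K(G,1)\to K(Q,1)$. For any $\varepsilon>0$, the class
$\beta$ is pulled back from the class of a homogeneous cocycle $f$ on $G$ with
$\|f\|_\infty\leq\|\beta\|_\infty+\varepsilon$. We may take $f$ alternating,
since alternation does not increase norms. Theorem~\ref{th:cocycle} with $X=G$
and the naturality of $\int_F$ give the first inequality.

If $B$ is a closed oriented $2k$-manifold, then
$\langle\beta,e^k\cap[E]\rangle=\langle\int_Fe^k\beta,[B]\rangle$. Taking the
supremum over $\|\beta\|_\infty\leq1$ gives the second inequality, and taking
$\beta=e$ gives the third. For hyperbolic $B$, both $\|B\|$ and $|\chi(B)|$ are
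positive multiples of the volume, with factors depending only on $k$
\cite{Gromov}. The last statement follows because $\chi(E)=\chi(F)\chi(B)$.
\end{proof}

\section{Norms of stable classes and the commensurator}

Give the variable $t_i$ the weight $i$. By \cite{MW}, a stable class of degree
$2d$ is $R(e_1,e_2,\dots)$ for a unique real polynomial $R(t_1,t_2,\dots)$ which
is homogeneous of weight $d$. By the {\it degree} of $R$ we mean its ordinary
degree, namely the largest number of factors in one of its monomials.

\begin{theorem}
Let $R\neq0$ be homogeneous of weight $d\geq1$ and have degree $r$. There are
constants $c,C>0$ such that the class $R(e_1,e_2,\dots)\in H^{2d}(\Mg)$ satisfies
$$
c\,g^r\leq\|R(e_1,e_2,\dots)\|_\infty\leq C\,g^r
$$
for all sufficiently large $g$. In particular, $\|e_k\|_\infty$ has exact order
$g$ for every $k\geq1$.
\label{th:growth}
\end{theorem}

The divergence of these norms is due to Kastenholz \cite{Kastenholz}. The lower
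bound below uses only the familiar device of repeating one family on many
disjoint subsurfaces; what is new is the matching upper bound.

\begin{proof}
By Theorem~\ref{th:main} and submultiplicativity, a monomial of weight $d$ with
$j\leq r$ factors has norm at most $(21/4)^d(2g-2)^j$. This gives the upper
bound.

Write $R=R_1+\dots+R_r$, where $R_j$ collects the monomials with $j$ factors.
Let ${\mathcal M}_{h,1}$ be the mapping class group of a surface of genus $h$
with one boundary component. In any fixed degree, the polynomial algebra on the
$e_i$ injects into $H^*({\mathcal M}_{h,1})$ for large $h$
\cite{Miller}\cite{Morita87}\cite{Harer}. We may therefore fix $h$ and a
$2d$-cycle $z$ of ${\mathcal M}_{h,1}$ on which $R_r(e_1,e_2,\dots)$ does not
vanish. Let $N$ be the $\ell^1$-norm of this cycle.

For $g\geq h$, embed $m=\lfloor g/h\rfloor$ disjoint copies of the bordered
surface in $F$. Letting a mapping class act on all the copies at once defines a
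homomorphism $\iota:{\mathcal M}_{h,1}\to\Mg$. The classes $e_i$ with $i\geq1$
are additive over disjoint subsurfaces (\cite{Miller}\cite{Morita87}; see also
\cite[\S4]{Bowden}), so $\iota^*e_i=m\,e_i$. Hence
$$
N\,\|R(e_1,e_2,\dots)\|_\infty\geq
\Bigl|\sum_{j=1}^r m^j\langle R_j(e_1,e_2,\dots),z\rangle\Bigr| .
$$
The sum is a polynomial in $m$ of degree exactly $r$ whose coefficients do not
depend on $g$, and the lower bound follows.
\end{proof}

Theorem~\ref{th:main} also has a form which does not mention the genus. The
commensurator $\cC$ is the modular group studied by Biswas, Nag and Sullivan
\cite{BNS} and by Odden \cite{Odden} in connection with the universal hyperbolic
solenoid. It does not change when $\pi$ is replaced by $\pi'$. If we start from
genus two, it thus contains ${\mathcal M}_{g',*}$ for every $g'\geq2$.

\begin{theorem}
For each $k\geq1$, there is a bounded cohomology class
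$\kappa_k\in H_b^{2k}(\cC)$ of norm at most $(21/4)^k$ whose restriction to the
normalizer of every finite index subgroup $\pi'\subset\pi$ maps to
$$
\frac{e_k}{2g'-2}\in H^{2k}({\mathcal M}_{g',*}).
$$
The classes $\kappa_1,\kappa_2,\dots$ are algebraically independent.
\end{theorem}

\begin{proof}
Take $G=\cC$ and $X=\Omega$. Given marked laminations $\mu_0,\dots,\mu_{2k}$,
choose $\pi'$ fixing all of them, and set
$$
U_k(\mu_0,\dots,\mu_{2k})=\frac{(-1/2)^{k+1}}{2g'-2}\,
\bigl\langle K_{\mu_0\mu_1\mu_2}\cdots K_{\mu_{2k-2}\mu_{2k-1}\mu_{2k}}\om,\
[F']\bigr\rangle .
$$
Passing to a subgroup of index $n$ in $\pi'$ multiplies both the pairing and
$2g'-2$ by $n$, so $U_k$ does not depend on $\pi'$. Given $\varphi\in\cC$, we may
therefore assume that $\varphi\pi'\varphi^{-1}\subset\pi$. Conjugation by
$\varphi$ preserves the genus and the fundamental class, so the equivariance of
$K$ shows that $U_k$ is $\cC$-invariant. It is a cocycle by \eqref{eq:Kcocycle}
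and the Leibniz rule, applied with one subgroup fixing all $2k+2$ laminations
involved. By \eqref{eq:Knorm} and \eqref{eq:pair}, we have $|U_k|\leq(21/4)^k$.

Choose $\mu$ fixed by $\pi$, and let $\kappa_k$ be the class of
$$
(\varphi_0,\dots,\varphi_{2k})\longmapsto
U_k(\varphi_0\mu,\dots,\varphi_{2k}\mu).
$$
The set $\Omega$ and the operators $K$ are the same for $F'$ as for $F$. On the
normalizer of $\pi'$, this cocycle is therefore the pull back of the cocycle of
Theorem~\ref{th:main} for $F'$, divided by $2g'-2$.

A nontrivial polynomial relation among the $\kappa_k$ would now give one among
the $e_k$ in $H^*({\mathcal M}_{g',*})$, and hence in
$H^*({\mathcal M}_{g',1})$, in a fixed degree and for arbitrarily large $g'$.
This contradicts the injectivity quoted in the proof of Theorem~\ref{th:growth}.
\end{proof}

\section{Concluding remarks}

The constant $21/4$ comes from a crude count of edges, and for $k=1$ it is worse
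than the constant given by the known signature inequalities. By
Theorem~\ref{th:growth}, the ratio $\|e_k\|_\infty/(2g-2)$ stays between two
positive constants for large $g$. We do not know whether it converges, or how its
limit points depend on $k$. The operators $K_{q_0q_1q_2}$ play the role of a
curvature, and we have used no cancellation in their products. It may be possible
to improve the dependence on $k$ by alternating over the variables $q_i$.

The map $\beta\mapsto\int_Fe\,\beta$ is the Becker-Gottlieb transfer of the
bundle. The case $k=1$ of Corollary~\ref{cor:bundles} says that in degree two its
norm is at most $\frac{21}{2}|\chi(F)|$, whatever the monodromy. One may ask
whether a bound linear in $|\chi(F)|$ holds in every degree. Our argument does
not decide this, because an arbitrary bounded class of higher degree need not be
represented by a bounded cocycle of type $(n,2)$. A natural approach is to
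continue the sequence $\om$, $a_{\mu_0}$, $b_{\mu_0\mu_1}$ by uniformly bounded
cocycles in $Z(C_n)$ attached to $n+1$ marked laminations. Two laminations
determine a flat metric, but we know of no equally effective geometry attached to
three or more.

\end{document}
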